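\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{\sf Mod}
\DeclareMathOperator{\Hom}{\sf Hom}
\DeclareMathOperator{\Map}{\sf Map}
\DeclareMathOperator{\Perf}{\sf Perf}
\DeclareMathOperator{\qc}{\sf QC}
\DeclareMathOperator{\Rep}{\sf Rep}
\DeclareMathOperator{\Loc}{\sf LocSys}
\DeclareMathOperator{\Ch}{\sf Ch}
\DeclareMathOperator{\Sk}{\sf Sk}
\DeclareMathOperator{\SkCat}{\sf SkCat}
\DeclareMathOperator{\SkAlg}{\sf SkAlg}
\DeclareMathOperator{\Sym}{\sf Sym}
\DeclareMathOperator{\Spec}{\sf Spec}
\DeclareMathOperator{\Ext}{\sf Ext}
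\DeclareMathOperator*{\colim}{\sf colim}
\newcommand{\DR}{{\sf DR}}
\newcommand{\ev}{{\sf ev}}
\newcommand{\ad}{{\sf ad}}
\newcommand{\cupp}{{\sf cup}}
\newcommand{\hb}{[\![\hbar]\!]}
\newcommand{\hMod}{\widehat{\sf Mod}}
\newcommand{\hPr}{\widehat{\sf Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eop}{~\hfill$\Diamond$}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cV{\mathcal V}
\def\BB{\mathbb B}\def\CC{\mathbb C}\def\EE{\mathbb E}\def\GG{\mathbb G}
\def\OO{\mathbb O}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\sB{\mathsf B}

\begin{document}

\title{Locality of Quantized Betti Mapping Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Francis--Gwilliam--Kaipa quantization of Betti mapping stacks is a topological field theory for every perfect shifted Poisson target. For stacks of local systems we identify it with the theory defined by quantum groups, in dimensions up to three. We deduce that the ${\sf SU}(2)$ Witten--Reshetikhin--Turaev invariants of links in any closed $3$-manifold define, to all orders at large level, a state of this quantization supported on the unitary flat connections.
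\end{abstract}

\subjclass[2020]{Primary 14A30, 57R56. Secondary 55N35, 53D55, 57K16, 57K31.}

\maketitle
\tableofcontents

\section{Introduction}

We prove that the quantization of Betti mapping stacks due to Francis, Gwilliam, and Kaipa~\cite{FGK} obeys the gluing laws of a topological field theory. For stacks of local systems, we identify this field theory with the one built from quantum groups. In particular, perturbative Chern--Simons theory, assembled over all flat connections, computes skein modules. We then compare it with Chern--Simons theory at finite level. The outcome is that the dependence of the Witten--Reshetikhin--Turaev invariants on a link is given, to all orders, by perturbation theory about the unitary flat connections.

The statements require some background from \cite{CPTVV} and~\cite{FGK}.

A derived Artin stack $X$ has an algebra of {\em mixed principal parts} $\cP_X$. This is a presheaf on the de Rham stack $X_\DR$, whose fiber at a point is a filtered model for functions on the formal neighborhood of that point. An $n$-shifted Poisson structure $\pi$, with $n\geq 1$, deforms it to an $\EE_{n+1}$-algebra $\cP_X^\pi$ depending on a formal parameter $\hbar$. Let $M$ be a $d$-manifold with a framing of $M\times\RR^{n+1-d}$, and let $X^M$ be the Betti mapping stack. Factorization homology, formed separately at each point of $X^M_\DR$, gives a deformation
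\[
\cP^\pi_{X^M}=\int_M\ev^*\cP^\pi_X
\]
of $\cP_{X^M}$. Its flat sections form a complex $Z_\pi(M)$ deforming the functions on $X^M$. For $d\leq n$, its perfect modules form a category $\Perf^\pi(X^M)$.

This construction takes a colimit over $M$ and then a limit over $X^M_\DR$, so it is not evident that the result can be computed by cutting up $M$. Also, $\Perf^\pi(X^M)$ may be too small, since a perfect complex need not deform. We enlarge it to a category $\qc^\pi(X^M)$ whose reduction modulo $\hbar$ is all of $\qc(X^M)$. Our results then rest on one principle:
\begin{quote}
each gluing law for quasi-coherent sheaves on $X^M$ survives quantization.
\end{quote}
The classical gluing laws are due to Ben-Zvi, Francis, and Nadler~\cite{BZFN}. They hold for {\em perfect} stacks, such as quotients of quasi-projective derived schemes by linear actions of affine algebraic groups.

\begin{theorem}\label{main.local}
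Let $X$ be a perfect stack with an $n$-shifted Poisson structure $\pi$, where $n\geq1$.
\begin{enumerate}
\item For $d\leq n$ and a $d$-manifold $M$ with a framing of $M\times\RR^{n+1-d}$, there is an equivalence of $\EE_{n-d}$-monoidal categories
\[
\int_M\qc^\pi(X)\simeq\qc^\pi(X^M)~.
\]
\item A framed $(n+1)$-dimensional cobordism $W$ from $N_0$ to $N_1$ defines a functor
\[
Z_\pi(W)\colon\qc^\pi(X^{N_0})\longrightarrow\qc^\pi(X^{N_1})~.
\]
These functors respect composition and disjoint union. For closed $W$ they recover the complex $Z_\pi(W)$ of \cite{FGK}.
\end{enumerate}
\end{theorem}

The case of most interest is $X=\sB\GG$, for $\GG$ a connected complex semisimple group. Here $X^M=\Loc_\GG(M)$, and a $2$-shifted Poisson structure is a level $\lambda\in\Sym^2(\fg)^\GG$. For $t\in\hbar\Sym^2(\fg)^\GG\hb$, let $\Rep_t(\GG)$ be Drinfeld's ribbon category with double braiding $e^t$. When $t$ is nondegenerate, it is the category of representations of the quantum group~\cite{Dr}. The comparison between the quantization of \cite{FGK} and that of Ben-Zvi, Brochier, and Jordan~\cite{BBJ} is left open in \cite[\S8]{FGK}. We settle it, and extend it to dimension three.

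\begin{theorem}\label{main.qg}
For each level $\lambda$ there is $t=\hbar\lambda+O(\hbar^2)$ with the following properties.
\begin{enumerate}
\item The braided monoidal category $\qc^\lambda(\sB\GG)$ is the category of $\hbar$-complete modules over $\Rep_t(\GG)$.
\item For a surface $\Sigma$ with a framing of $\Sigma\times\RR$, the category $\qc^\lambda(\Loc_\GG(\Sigma))$ is the derived factorization homology of the ribbon category $\Rep_t(\GG)$. Modulo any power of $\hbar$, it has a t-structure whose heart is the category of \cite{BBJ}.
\item For a closed connected framed $3$-manifold $M$ and $m\geq1$, there is a canonical isomorphism
\[
\Sk(M)/\hbar^m\cong H^0\bigl(Z_\lambda(M)\bigr)/\hbar^m~,
\]
where $\Sk(M)$ is the skein module defined by $\Rep_t(\GG)$. It sends a link $L$ to a Wilson observable $W_L$, defined in a neighborhood of $L$.
\end{enumerate}
\end{theorem}

Now let $\GG={\sf SL}_2$, with $\lambda$ dual to the trace form. Then $t=u\lambda$ for a series $u=\hbar+O(\hbar^2)$, and $\Sk(M)$ is the Kauffman bracket skein module at $A=-e^{u/4}$. Let $Z_r(M,L)$ be the Witten--Reshetikhin--Turaev invariant of a framed link $L\subset M$ at $A_r=-e^{\pi i/2r}$, that is, at level $r-2$. Witten~\cite{Wit} predicts that for large $r$ it is computed by perturbation theory about the flat ${\sf SU}(2)$-connections.

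Let $\OO$ be the ring of sequences of polynomial growth in $r$, modulo those that are $O(r^{-\infty})$. The substitution $u=2\pi i/r$ makes it a $\CC\hb$-algebra. For an open subset $U$ of the character variety $\Ch(M)$, let $Z_\lambda(M;U)$ be the complex of quantum observables defined over $U$. The following needs no hypothesis on the flat connections of $M$.

\begin{theorem}\label{main.wrt}
Let $M$ be a closed connected framed $3$-manifold, and let $U\subset\Ch(M)$ be any Zariski open set containing the ${\sf SU}(2)$-characters. There is a $\CC\hb$-linear functional
\[
\mathsf Z\colon H^0\bigl(Z_\lambda(M;U)\bigr)\longrightarrow\OO
\]
such that $\mathsf Z(W_L)=\bigl(Z_r(M,L)\bigr)_r$ for every framed link $L$.
\end{theorem}

Call a semisimple local system $\rho$ {\em nondegenerate} if $H^1(M;\ad\rho)=0$. Near such a $\rho$, every observable of degree zero is a multiple of the unit. The multiple corresponding to $W_L$ is the {\em perturbative expectation value} $\langle L\rangle_\rho\in\CC[\![u]\!]$.

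\begin{cor}\label{main.cor}
Suppose that every flat ${\sf SU}(2)$-connection on $M$ is nondegenerate. There are sequences $z_\rho(r)$ of polynomial growth, one for each of these finitely many connections, such that for every framed link $L$
\[
Z_r(M,L)=\sum_\rho z_\rho(r)\,\langle L\rangle_\rho\big|_{u=2\pi i/r}\qquad\text{in }\OO~.
\]
\end{cor}

The coefficients $z_\rho$ do not depend on $L$, and reducible connections are allowed. The comparison also yields arithmetic information about perturbation theory.

\begin{cor}\label{main.int}
Let $\rho$ be a nondegenerate ${\sf SL}_2(\CC)$-local system on $M$, with trace field $K$. There is an integer $\Delta\geq1$ such that, for every framed link $L$,
\[
\langle L\rangle_\rho\in\cO_K[1/\Delta][\![A+1]\!]~.
\]
\end{cor}

This applies to the holonomy of every closed oriented hyperbolic $3$-manifold. It is a Wilson loop version of the arithmeticity conjectured in \cite{DGLZ}, with integrality of the kind found by Ohtsuki~\cite{Oht} at the trivial connection.

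\begin{remark}
The closest predecessor of Theorem~\ref{main.qg} is the work of Costello, Francis, and Gwilliam~\cite{CFG}. They relate the $\EE_3$-algebra of observables at the trivial connection to the quantum group, and recover the invariants of links in $\RR^3$. On the side of quantum groups we use \cite{Coo,KKMP} for surfaces and \cite{GJS} for $3$-manifolds. The view of a skein module as a tensor product of two quantized Lagrangians comes from \cite{GJS,GS}. The idea of locating the states of the finite level theory by means of curve operators comes from \cite{MN,CM}.
\eop\end{remark}

\begin{remark}
Corollary~\ref{main.cor} is not the whole of Witten's conjecture. He also predicts $z_\rho$ in terms of the Chern--Simons invariant and the torsion of $\rho$, and we neither compute $z_\rho$ nor bound it from below. We do not compute the higher terms of $t$. Throughout, perturbation theory means the construction of \cite{FGK}; we do not compare it with the integrals of Axelrod and Singer~\cite{AS}.
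\eop\end{remark}

\subsection{Overview of the paper}
\begin{itemize}
\item In {\bf Section~\ref{sec.formal}}, we state the results we need on principal parts and perfect stacks.
\item In {\bf Section~\ref{sec.qc}}, we pass from a deformation of principal parts to a deformation of the whole category of quasi-coherent sheaves.
\item In {\bf Section~\ref{sec.local}}, we prove the gluing laws.
\item In {\bf Section~\ref{sec.bg}}, we identify the quantizations of $\sB\GG$ and of local systems on surfaces.
\item In {\bf Section~\ref{sec.skein}}, we treat $3$-manifolds and define expectation values.
\item In {\bf Section~\ref{sec.wrt}}, we prove the results on large level asymptotics and integrality.
\end{itemize}

\subsection{Conventions}
\begin{itemize}
\item The ground field $\Bbbk$ has characteristic zero. From Section~\ref{sec.bg} on, $\Bbbk=\CC$.
\item Categories are $\infty$-categories unless called ordinary. Tensor products, quotients by $\hbar$, and completions of complexes are derived.
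\item Stacks are derived Artin stacks, locally of finite presentation over $\Bbbk$.
\item Manifolds are smooth, and are interiors of compact manifolds with corners.
\item Complexes are graded cohomologically. Connective means concentrated in degrees $\leq0$.
\end{itemize}

\section{Formal Localization}\label{sec.formal}

In this section we state the results of \cite{CPTVV,FGK,BZFN} on which we rely.

\subsection{Principal Parts}
For a stack $Y$, let $\cV_Y$ be the category of presheaves of graded mixed modules over the crystalline structure sheaf $\cD_{Y_\DR}$, on the affines over $Y_\DR$. Limits and colimits in $\cV_Y$ are computed pointwise and weight by weight. A map $Y\to Y'$ gives a symmetric monoidal restriction functor $\cV_{Y'}\to\cV_Y$ that preserves them. We omit restrictions from the notation. The principal parts $\cP_Y$ form a commutative algebra in $\cV_Y$.

Write $E(j)$ for $E$ with its weights raised by $j$, and $\Hom$ for the complex of weight-preserving maps. Thus $\Hom(\one,E)=\Gamma(Y_\DR,|E|)$, where $|E|=\prod_{j\geq0}E_j$ is the realization. The element $1\in|\Bbbk(1)|$ defines a natural map
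\[
\tau\colon E\longrightarrow E(1)~.
\]
It is an equivalence on realizations when $E$ has non-negative weights. Set
\[
\Hom^\tau(E,F):=\colim_j\Hom(E,F(j))~.
\]

\begin{theorem}[\cite{CPTVV} Section 2.4]\label{formloc}
There is a fully faithful, exact, symmetric monoidal functor $\phi\colon\Perf(Y)\to\Mod_{\cP_Y}(\cV_Y)$, with values in modules of non-negative weights. It takes pullback along $Y\to Y'$ to extension of scalars along $\cP_{Y'}\to\cP_Y$.
\end{theorem}

For $F,F'\in\Perf(Y)$, duality gives
\begin{equation}\label{stable}
\Hom_{\cP_Y}\bigl(\phi F,\phi F'(j)\bigr)\simeq\Gamma\bigl(Y_\DR,|\phi(F^\vee\otimes F')(j)|\bigr)\simeq\Hom(F,F')\quad\text{for } j\geq0~.
\end{equation}
Let $\cE_Y$ be the thick subcategory generated by the modules $\phi F(j)$, for $j\in\ZZ$. By \eqref{stable}, the colimit defining $\Hom^\tau$ is eventually constant on $\cE_Y$, and inverting $\tau$ in $\cE_Y$ gives back $\Perf(Y)$.

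\begin{theorem}[\cite{FGK} Sections 4 and 6]\label{fgk}
For a stack $X$ and a manifold $M$, the natural map of commutative algebras in $\cV_{X^M}$
\[
\int_M\ev^*\cP_X\simeq\colim_{x\in M}\ \ev_x^*\cP_X\longrightarrow\cP_{X^M}
\]
is an equivalence.
\end{theorem}

\subsection{Perfect Stacks}
A quasi-compact stack $Y$ is {\em perfect} if it has affine diagonal and $\qc(Y)$ is the ind-completion of $\Perf(Y)$.

\begin{theorem}[\cite{BZFN} Sections 3 and 4]\label{bzfn}
Perfect stacks are closed under fiber products, and a stack affine over a perfect stack is perfect. Pushforward along a map of perfect stacks preserves colimits and satisfies base change. One has $\qc(Y\times Y')\simeq\qc(Y)\otimes\qc(Y')$. For $X$ perfect and $M$ a manifold, $X^M$ is perfect, and the natural functor $\int_M\qc(X)\to\qc(X^M)$ is an equivalence.
\end{theorem}

\begin{lemma}\label{bounded}
If $Y$ is perfect and $F\in\Perf(Y)$, then $\Ext^j(F,F)=0$ for $j\gg0$.
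\end{lemma}
\begin{proof}
Let $E=F^\vee\otimes F$. It is bounded above on each affine over $Y$, so there the sum $\bigoplus_{j\geq0}E[j]$ is also the product. The same therefore holds in $\qc(Y)$. Global sections preserves both sums and products. Hence $\bigoplus_{j\geq 0}H^j(Y,E)\to\prod_{j\geq 0}H^j(Y,E)$ is bijective.
\end{proof}

\section{Quantum Quasi-Coherent Sheaves}\label{sec.qc}

In this section we build a deformation of $\qc(Y)$ from a deformation of $\cP_Y$.

\subsection{Complete Categories}
Let $\hMod$ be the symmetric monoidal category of $\hbar$-complete complexes of $\Bbbk\hb$-modules. Let $\hPr$ be the category of presentable categories tensored over $\hMod$. For $\cC\in\hPr$, write $\cC/\hbar:=\cC\otimes_{\hMod}\Mod_\Bbbk$.

\begin{lemma}\label{nakayama}
The functor $\cC\mapsto\cC/\hbar$ is symmetric monoidal, preserves colimits, and detects equivalences.
\end{lemma}
\begin{proof}
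The first two claims hold for any extension of scalars. The unit of $\hMod$ is the colimit of the objects $(\Bbbk\hb/\hbar^m)[-1]$. So an object $c\in\cC$ vanishes if $c/\hbar$ does.

Let $F$ be a morphism that is an equivalence modulo $\hbar$, and let $G$ be its right adjoint. The category $\cC/\hbar$ consists of the $\Bbbk$-modules in $\cC$. As $\Bbbk$ is dualizable in $\hMod$, both $F$ and $G$ commute with tensoring by $\Bbbk$, and they induce the adjunction modulo $\hbar$. Thus the cofibers of the unit and counit vanish modulo $\hbar$, and so they vanish.
\end{proof}

\subsection{The Category $\qc(B)$}
As in \cite{FGK}, give $\hbar$ weight $2$ and degree $0$, and let $\cV_Y[\hbar]$ denote the $\Bbbk[\hbar]$-modules in $\cV_Y$. Thus $E/\hbar$ is the cofiber of $\hbar\colon E(2)\to E$. The realization of $\Bbbk[\hbar]$ is $\Bbbk\hb$, whose generator acts on mapping complexes by $\hbar\tau^2$.

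\begin{lemma}\label{homs}
Let $B$ be an associative algebra in $\cV_Y[\hbar]$, and let $E,F$ be $B$-modules, with the weights of $F$ bounded below. Suppose that the sequence $\Hom_{B/\hbar}(E/\hbar,(F/\hbar)(j))$ is constant for $j\geq j_0$. Then so is $\Hom_B(E,F(j))$. Moreover $\Hom^\tau_B(E,F)$ is $\hbar$-complete, with reduction $\Hom^\tau_{B/\hbar}(E/\hbar,F/\hbar)$.
\end{lemma}
\begin{proof}
The tower $\cdots\to F(j+4)\to F(j+2)\to F(j)$ has limit zero, because each weight is eventually zero. Applying $\Hom_B(E,-)$ gives a complete filtration on $\Hom_B(E,F(j))$ with layers $\Hom_{B/\hbar}(E/\hbar,(F/\hbar)(j+2i))$, for $i\geq0$. For $j\geq j_0$, the map $\tau$ is an equivalence on every layer, hence an equivalence. It then identifies the filtration with the $\hbar$-adic one.
\end{proof}

A {\em deformation} of $\cP_Y$ is an associative algebra $B$ in $\cV_Y[\hbar]$, of non-negative weights, with an equivalence $B/\hbar\simeq\cP_Y$. Let $\cR$ be the thick subcategory of graded mixed $\Bbbk[\hbar]$-modules generated by the $\Bbbk[\hbar](j)$. Inverting $\tau$ in $\cR$ gives $\Perf(\Bbbk\hb)$.

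\begin{definition}\label{defqc}
For a deformation $B$, let $\cK(B)$ be the category of left $B$-modules $E$ whose weights are bounded below and for which $E/\hbar\in\cE_Y$. Set
\[
\cK^\tau(B):=\cK(B)\otimes_\cR\Perf(\Bbbk\hb)~.
\]
Its mapping complexes are the $\Hom^\tau_B$. The category $\qc(B)\in\hPr$ of {\em quantum quasi-coherent sheaves} consists of the $\hbar$-complete right modules over $\cK^\tau(B)$.
\end{definition}

The category $\cK(B)$ is essentially small, since each object is the limit of a tower with layers in $\cE_Y$. Let $\Perf(B)\subset\cK(B)$ consist of the modules whose reduction lies in the image of $\phi$. These are the quantum perfect modules of \cite[\S3.2]{FGK}: the two conditions defining those can be checked modulo $\hbar$, as weights are bounded below. By \eqref{stable} and Lemma~\ref{homs}, the functor $\Perf(B)\to\qc(B)$ is fully faithful.

We will use the following observation twice. For $F\in\Perf(Y)$, regard $\phi F$ as a $B$-module through $B\to\cP_Y$. The cofiber sequence $\Bbbk(2)[1]\to\Bbbk\otimes_{\Bbbk[\hbar]}\Bbbk\to\Bbbk$ gives a cofiber sequence of $\cP_Y$-modules
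\begin{equation}\label{koszul}
\phi F(2)[1]\longrightarrow(\phi F)/\hbar\longrightarrow\phi F~.
\end{equation}
In particular $\phi F\in\cK(B)$, whether or not $F$ deforms.

\begin{prop}\label{flat}
If $Y$ is perfect, reduction modulo $\hbar$ is an equivalence
\[
\qc(B)/\hbar\simeq\qc(Y)~.
\]
\end{prop}
\begin{proof}
The left side is the category of modules over $\cK^\tau(B)\otimes_{\Bbbk\hb}\Bbbk$. By Lemma~\ref{homs}, reduction embeds this small category fully faithfully in $\Perf(Y)$. It remains to show that the image generates $\Perf(Y)$ as a thick subcategory.

Let $F\in\Perf(Y)$. By \eqref{koszul}, the image contains the fiber of a map $o\colon F\to F[2]$. So the thick subcategory it generates contains the fiber of $o^j$ for every $j$. By Lemma~\ref{bounded}, $o^j=0$ for large $j$, and then $F$ is a retract of that fiber.
\end{proof}

\begin{remark}
Replacing an obstructed object by the cone of its obstruction is the method of Lowen and Van den Bergh~\cite{LVdB} for deformations of schemes.
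\eop\end{remark}

\begin{lemma}\label{lift}
If $F\in\Perf(Y)$ has $\Ext^2(F,F)=0$, then $F$ is the reduction of an object of $\Perf(B)$.
\end{lemma}
\begin{proof}
Write $F$ for $\phi F$. By \eqref{stable}, every map $F\to F(j)[2]$ with $j\geq0$ is null. We construct $B$-modules $E_m$ with $E_m/\hbar\simeq F\oplus F(2m)[1]$. Take $E_1=F$, using \eqref{koszul}.

Given $E_m$, the projection $E_m/\hbar\to F(2m)[1]$ is adjoint to a map of $B$-modules $E_m\to F(2m)[1]$. Let $E_{m+1}$ be its fiber. The projection factors as
\[
E_m/\hbar\longrightarrow(F/\hbar)(2m)[1]\longrightarrow F(2m)[1]~.
\]
The composite has fiber $F$, and by \eqref{koszul} the second map has fiber $F(2m+2)[2]$. So $E_{m+1}/\hbar$ is the fiber of a map $F\to F(2m+2)[2]$, which is null. This completes the induction. The map $E_{m+1}\to E_m$ is an equivalence in weights below $2m$. Hence $E=\lim E_m$ has non-negative weights and $E/\hbar\simeq F$.
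\end{proof}

\section{Locality}\label{sec.local}

In this section we prove Theorem~\ref{main.local}. Fix a perfect stack $X$. The only property of $\cP_X^\pi$ that we use is that it is an $\EE_{n+1}$-algebra in $\cV_X[\hbar]$, of non-negative weights, whose reduction is the commutative algebra $\cP_X$. Such an algebra is constructed from $\pi$ in \cite[\S3]{FGK}, using \cite{Tom} and formality.

\subsection{Functoriality in the Source}
We need the algebras $\cP^\pi_{X^M}$ to be functorial in $M$, although they live on different stacks.

Let $\sf Pairs$ be the category of pairs $(\cV,E)$, where $\cV$ is a presentably symmetric monoidal category over graded mixed $\Bbbk[\hbar]$-modules, and $E\in\cV$. A morphism consists of a symmetric monoidal, colimit-preserving functor $F$ and a map $F(E)\to E'$. The tensor product is $(\cV\otimes\cV',E\boxtimes E')$. The projection $(\cV,E)\mapsto\cV$ is a coCartesian fibration compatible with tensor products. A colimit is computed by forming the colimit of the categories, and then the colimit of the objects inside it. In particular, the tensor product preserves sifted colimits.

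The pair $(\cV_X[\hbar],\cP_X^\pi)$ is an $\EE_{n+1}$-algebra in $\sf Pairs$. Its factorization homology is a symmetric monoidal functor on framed $(n+1)$-manifolds $W$~\cite{AF}. The first component is the colimit $W\otimes\cV_X[\hbar]$ of symmetric monoidal categories. The evaluation maps give a natural functor $W\otimes\cV_X[\hbar]\to\cV_{X^W}[\hbar]$. Pushing forward along it, we obtain a lax symmetric monoidal functor
\begin{equation}\label{functor}
W\longmapsto\bigl(\cV_{X^W}[\hbar],\cP_W\bigr)~.
\end{equation}
The object $\cP_W$ is the colimit, over disjoint unions of disks in $W$ with centers $x_i$, of the objects $\bigotimes_i\ev_{x_i}^*\cP_X^\pi$. For $W=M\times\RR^{n+1-d}$ it is therefore the algebra $\cP^\pi_{X^M}$ of \cite{FGK}. It has non-negative weights. By Theorem~\ref{fgk}, the reduction of \eqref{functor} is $W\mapsto(\cV_{X^W},\cP_{X^W})$.

\subsection{Manifolds of Dimension at Most $n$}
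Let $\sf Mfld$ be the symmetric monoidal category of $n$-manifolds $N$ with a framing of $N\times\RR$, and embeddings. For $N\in\sf Mfld$, the manifold $N\times\RR$ is an associative algebra under stacking. So $\cP_N:=\cP_{N\times\RR}$ is a deformation of $\cP_{X^N}$.

\begin{definition}
Set $\qc^\pi(X^N):=\qc(\cP_N)$ and $\cK^\tau(N):=\cK^\tau(\cP_N)$. For $M$ of dimension $d\leq n$, set $\qc^\pi(X^M):=\qc^\pi(X^{M\times\RR^{n-d}})$.
\end{definition}

Passing to modules \cite[\S4.8.5]{HA} turns \eqref{functor} into a lax symmetric monoidal functor $N\mapsto\Mod_{\cP_N}$. Its structure functors are composites of restriction, tensor product, and extension of scalars. They preserve boundedness of weights. Modulo $\hbar$ they are pullback and tensor product of perfect complexes, by Theorem~\ref{formloc}. Hence they preserve the subcategories $\cK(\cP_N)$. The remaining steps of Definition~\ref{defqc} are symmetric monoidal, so we obtain a lax symmetric monoidal functor
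\[
\qc^\pi(X^{-})\colon{\sf Mfld}\longrightarrow\hPr~.
\]
By Proposition~\ref{flat}, its reduction is the functor $\qc(X^{-})$.

\begin{theorem}\label{local}
The functor $\qc^\pi(X^{-})$ is symmetric monoidal. Writing $\qc^\pi(X)$ for its restriction to disks, the natural map
\[
\int_N\qc^\pi(X)\longrightarrow\qc^\pi(X^N)
\]
is an equivalence for all $N\in\sf Mfld$.
\end{theorem}
\begin{proof}
The lax monoidal structure maps are equivalences modulo $\hbar$ by Theorem~\ref{bzfn}, so they are equivalences by Lemma~\ref{nakayama}. Factorization homology is the left Kan extension from disks, and this gives the natural map. Reduction commutes with factorization homology, since it is symmetric monoidal and preserves colimits. So the reduction of the map is the equivalence $\int_N\qc(X)\to\qc(X^N)$ of Theorem~\ref{bzfn}. Apply Lemma~\ref{nakayama} again.
\end{proof}

The manifold $M\times\RR^{n-d}$ is an $\EE_{n-d}$-algebra in $\sf Mfld$, so Theorem~\ref{main.local}(1) follows.

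\subsection{Cobordisms}
By a {\em cobordism} from $N_0$ to $N_1$ we mean a framed $(n+1)$-manifold $W$, given as the interior of a compact manifold with corners that has $N_0$ and $N_1$ as interiors of disjoint faces. The $N_i$ need not be closed. Collars make $\cP_W$ a $(\cP_{N_1},\cP_{N_0})$-bimodule in $\cV_{X^W}[\hbar]$.

\begin{definition}
For $E_i\in\cK(\cP_{N_i})$, set
\[
Z_W(E_1,E_0):=\Hom^\tau_{\cP_{N_1}}\bigl(E_1,\ \cP_W\otimes_{\cP_{N_0}}E_0\bigr)~,
\]
computed in $\cV_{X^W}[\hbar]$.
\end{definition}

Let $p_i\colon X^W\to X^{N_i}$ be the restrictions, and let $\bar E_i\in\Perf(X^{N_i})$ be the reductions. By Theorem~\ref{formloc} and Lemma~\ref{homs}, the complex $Z_W(E_1,E_0)$ is complete, and
\begin{equation}\label{reduction}
Z_W(E_1,E_0)/\hbar\simeq\Hom_{\qc(X^W)}(p_1^*\bar E_1,\ p_0^*\bar E_0)~.
\end{equation}
Thus $Z_W$ is a complete bimodule over $\cK^\tau(N_1)$ and $\cK^\tau(N_0)$. Equivalently, it is a morphism $Z_\pi(W)\colon\qc^\pi(X^{N_0})\to\qc^\pi(X^{N_1})$ in $\hPr$. By \eqref{reduction}, its reduction is $p_{1*}p_0^*$. For closed $W$ it is the complex $\Gamma(X^W_\DR,|\cP_W|)$ of \cite{FGK}. An embedding $W\subset W'$ that restricts to embeddings $N_i\subset N_i'$ induces a map of bimodules, by \eqref{functor}.

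\begin{theorem}\label{gluing}
Cylinders are sent to identity functors, and there are natural equivalences
\[
Z_\pi(W')\circ Z_\pi(W)\simeq Z_\pi(W'\circ W)~,\qquad Z_\pi(W)\otimes Z_\pi(W')\simeq Z_\pi(W\sqcup W')~.
\]
\end{theorem}
\begin{proof}
For a cylinder, $\cP_W$ is the diagonal bimodule. Now let $W'$ be a cobordism from $N_1$ to $N_2$. Excision \cite{AF} gives $\cP_{W'}\otimes_{\cP_{N_1}}\cP_W\simeq\cP_{W'\circ W}$ in $\cV_{X^{W'\circ W}}[\hbar]$. After restriction to $X^{W'\circ W}_\DR$, maps $E_2\to\cP_{W'}\otimes E_1$ and $E_1\to\cP_W\otimes E_0$ can therefore be composed. This defines a map of complete bimodules
\[
Z_{W'}\,\widehat\otimes_{\cK^\tau(N_1)}\,Z_W\longrightarrow Z_{W'\circ W}~.
\]
By Proposition~\ref{flat} and \eqref{reduction}, its reduction is the base change map for the fiber product $X^{W'\circ W}\simeq X^{W'}\times_{X^{N_1}}X^W$. That is an equivalence by Theorem~\ref{bzfn}, and both sides are complete. In the same way, the tensor product of maps defines the comparison for disjoint unions, and its reduction is the K\"unneth equivalence.
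\end{proof}

This proves Theorem~\ref{main.local}(2).

\begin{remark}\label{opens}
Let $f$ be a function on $X^{N_1}$, and suppose that $N_0$ and $N_2$ are empty. The open substack $\{f\neq0\}$ and its preimages are perfect. So the same proof applies when every stack is replaced by the preimage of this substack.
\eop\end{remark}

\section{Quantizing $\sB\GG$ and Quantum Groups}\label{sec.bg}

In this section we prove parts (1) and (2) of Theorem~\ref{main.qg}. Let $\GG$ be connected and semisimple over $\CC$, and let $\cP^\lambda_{\sB\GG}$ be either of the $\EE_3$-algebras constructed in \cite[\S\S3,8]{FGK}.

Let $\cC\subset\Perf(\cP^\lambda_{\sB\GG})$ be the full subcategory of objects whose reduction is a representation in degree zero. It is closed under tensor products. Since $\GG$ is reductive, Lemma~\ref{lift} shows that every finite-dimensional representation occurs. By Lemma~\ref{homs}, the mapping complexes of $\cC$ are finite free $\CC\hb$-modules in degree zero. Thus $\cC$ is an ordinary braided monoidal category deforming $\Rep(\GG)$. Its objects generate modulo $\hbar$, so Lemma~\ref{nakayama} identifies $\qc^\lambda(\sB\GG)$ with the complete $\cC$-modules.

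\subsection{Deformations of $\Rep(\GG)$}
Recall that $\Rep_t(\GG)$ has associator $\Phi_{\sf KZ}(t_{12},t_{23})$ and braiding ${\sf flip}\circ e^{t/2}$. The following is Drinfeld's argument~\cite{Dr}, in the form we need.

\begin{lemma}\label{drinfeld}
Every braided deformation of $\Rep(\GG)$ over $\CC\hb$ is equivalent to some $\Rep_t(\GG)$. The $2$-groupoid of such deformations is discrete.
\end{lemma}
\begin{proof}
By semisimplicity, we may take the underlying category and the tensor functor to be undeformed. The remaining data are governed by the complex whose $j$-cochains are the natural endomorphisms of $V_1\otimes\cdots\otimes V_j$. This is the invariant part of the dual of the bar complex of $\cO(\GG)$. So antisymmetrization identifies its cohomology with
\[
\Ext^j_{\cO(\GG)}(\CC,\CC)^\GG=(\wedge^j\fg)^\GG~.
\]
These groups vanish for $j=1,2$. Order by order, it follows that a monoidal automorphism of the identity functor which is trivial modulo $\hbar$ is trivial. It also follows that a monoidal autoequivalence deforming the identity is isomorphic to the identity. This proves discreteness.

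Suppose a deformation agrees with $\Rep_t(\GG)$ modulo $\hbar^m$. Let $a$ and $b$ be the differences of the associators and of the braidings at order $m$. The pentagon says that $a$ is a cocycle, and one hexagon reads
\[
(\Delta\otimes1)b-b_{13}-b_{23}=a_{312}-a_{132}+a_{123}~.
\]
The left side is symmetric in the first two factors, so the antisymmetrization of $a$ is zero. After a twist at order $m$ we may then assume $a=0$. The hexagons now say that $b$ is primitive in each factor, so $b\in(\fg\otimes\fg)^\GG=\Sym^2(\fg)^\GG$. Replacing $t$ by $t+2\hbar^mb$ gives agreement modulo $\hbar^{m+1}$. The process converges $\hbar$-adically.
\end{proof}

\subsection{The First Order Term}
We may now write $\cC\simeq\Rep_t(\GG)$.

\begin{prop}\label{firstorder}
One has $t\equiv\hbar\lambda$ modulo $\hbar^2$.
\end{prop}
\begin{proof}
The signs below depend only on conventions. We orient $\EE_3(2)\simeq S^2$ so that the final one is positive.

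Let $\cA$ be the fiber of $\cP^\lambda_{\sB\GG}$ at the base point, viewed as a complete filtered $\EE_3$-algebra. Its reduction $\bar\cA$ is the Chevalley--Eilenberg algebra $\mathsf C^*(\fg)$, filtered by degree, and the fiber of $\phi V$ is $\mathsf C^*(\fg,V)$. In the associated graded algebra, the fundamental class of $\EE_3(2)$ sends $\xi,\eta\in\fg^\vee$ to $\hbar\lambda(\xi,\eta)$. This is the normalization of \cite{FGK}.

Each $c\in\EE_2(2)\simeq S^1$ gives a map of associative algebras $\mu_c\colon\cA\otimes\cA\to\cA$. The tensor product of modules is extension of scalars along $\mu_c$, and the double braiding is the monodromy in $c$. Modulo $\hbar$ this loop of maps is trivialized by commutativity. Modulo $\hbar^2$ it is therefore given by a filtered derived derivation $\delta$ of degree $-1$, from $\bar\cA\otimes\bar\cA$ to $\bar\cA(2)$.

Let $\fm$ be the maximal ideal of the formal group of $\GG\times\GG$, filtered by its powers. The cobar construction $Q$, which is the completed tensor algebra on $\fm[-1]$, is a free filtered resolution of $\bar\cA\otimes\bar\cA$. On generators, $\delta$ is a filtered map $\fm\to\bar\cA^0(2)=\CC(2)$. So it is a functional on $\fm/\fm^3$, and hence an element of $U(\fg\oplus\fg)$. There are no coboundaries, as $\bar\cA$ has no negative degrees.

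The module $\mathsf C^*(\fg\oplus\fg,V\boxtimes V')$ is represented by $Q\otimes V\otimes V'$, twisted by the Maurer--Cartan element $\alpha$ given by the matrix of $V\boxtimes V'$ minus the identity. Along the loop, with coordinate $s$, the image of $\alpha$ acquires the component $\hbar\,\delta(\alpha)\,ds$. The monodromy is therefore $1\pm\hbar\,\delta(\alpha)$, and $\delta(\alpha)$ is the action of $\delta$ on $V\otimes V'$. Since the double braiding is $e^t$, we get $t\equiv\pm\hbar\delta$.

It remains to evaluate $\delta$ on $\xi_1\eta_2\in\fm^2/\fm^3$, where the subscripts indicate the factor of $\GG\times\GG$. This can be done in the associated graded. There the generator $\xi_1\eta_2$ of $Q$ is the null-homotopy of the graded commutator of $\xi_1$ and $\eta_2$. Under additivity, $\EE_3(2)$ is the join of $\EE_1(2)$ and $\EE_2(2)$. The image of this null-homotopy under $\mu_c$ is the action on $\xi\otimes\eta$ of the meridian through $c$. As $c$ runs around the circle, these meridians sweep out the fundamental class. So $\delta(\xi_1\eta_2)=\pm\lambda(\xi,\eta)$.
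\end{proof}

This proves Theorem~\ref{main.qg}(1).

\subsection{Surfaces}
The categories $\cC$ attached to disks form an algebra over disks $D$ with a framing of $D\times\RR$. This tangential structure is classified by a map $S^2\to\sB{\sf SO}(2)$. Deformations of $\Rep(\GG)$ as such an algebra are the sections of a bundle over $S^2$, whose fiber is the $2$-groupoid of braided deformations. That fiber is discrete by Lemma~\ref{drinfeld}, so a section is determined by its value at a point. Hence our disk algebra is canonically the restriction of the oriented disk algebra defined by the ribbon category $\Rep_t(\GG)$. Theorem~\ref{local} now gives the first assertion of Theorem~\ref{main.qg}(2).

Fix $m\geq1$ and set $\Lambda=\CC\hb/\hbar^m$. The {\em skein category} $\SkCat(N)$ of an oriented surface has as objects the finite sets of framed points labelled by representations. Its morphisms are $\Lambda$-linear combinations of ribbon graphs in $N\times[0,1]$, modulo the local relations of $\Rep_t(\GG)$. The endomorphisms of the empty set form the skein algebra $\SkAlg(N)$. By \cite{Coo}, the skein category is the factorization homology of $\cC\otimes\Lambda$ in ordinary $\Lambda$-linear categories, and its free cocompletion is the category of \cite{BBJ}. See also~\cite{KKMP}.

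\begin{prop}\label{surfaces}
There is a category $\cS(N)$, enriched in connective $\Lambda$-modules and natural in $N\in\sf Mfld$, with
\[
\Mod\bigl(\cS(N)\bigr)\simeq\qc^\lambda(\Loc_\GG(N))\otimes\Lambda~,\qquad H^0\cS(N)\simeq\SkCat(N)~.
\]
In particular, $H^0(Z_\lambda(N\times\RR)\otimes\Lambda)\cong\SkAlg(N)$.
\end{prop}
\begin{proof}
Let $\cS(N)$ be the factorization homology of $\cC\otimes\Lambda$ in categories enriched in connective $\Lambda$-modules. The two functors $\Mod(-)$ and $H^0$, to presentable and to ordinary linear categories, are symmetric monoidal and preserve colimits. So both commute with factorization homology. Apply Theorem~\ref{local} and \cite{Coo}. The empty set corresponds to the free module $\cP_N$, whose endomorphisms are $Z_\lambda(N\times\RR)$.
\end{proof}

Modules over a connective category carry a t-structure whose heart is the modules over $H^0$. This completes the proof of Theorem~\ref{main.qg}(2).

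\section{Quantizing $\Loc_\GG(M)$ and Skein Modules}\label{sec.skein}

In this section we prove Theorem~\ref{main.qg}(3) and a localized form of it. Until Subsection~\ref{sub.expect}, all complexes and categories are tensored with $\Lambda$. All constructions are compatible with changing $m$.

The complex $Z_\lambda(M)$ is connective, because the functions on $\Loc_\GG(M)$ are the invariants in a connective algebra. So taking $H^0$ commutes with reduction modulo $\hbar^m$.

\subsection{Handlebodies}
Let $H$ be a framed handlebody with boundary $\Sigma$, viewed as a cobordism to the empty surface. It defines a covariant functor $Z_H$ on $\cS(\Sigma)$, with a distinguished element $1\in Z_H(\emptyset)$. We compare it with the functor $\Sk(H;-)$ of ribbon graphs in $H$ with prescribed endpoints.

Let $c\subset\Sigma$ be a simple closed curve, carrying two adjacent points labelled $V$ and $V^\vee$. They divide $c$ into a short arc and a long arc. Pushing these into $c\times[0,1]$ gives two morphisms
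\[
\cupp_V,\ \cupp_V^c\colon\emptyset\longrightarrow V\otimes V^\vee~.
\]
The handlebody is obtained from a collar by attaching $2$-handles along curves $c_1,\dots,c_g$, and one $3$-handle. By general position, every graph in $H$ can be moved into the collar, and an isotopy in $H$ decomposes into isotopies in the collar and slides over $2$-handles. Thus $\Sk(H;-)$ is the quotient of $\SkCat(\Sigma)(\emptyset,-)$ by the submodule generated by the elements $\cupp_V^{c_i}-\cupp_V$.

By \eqref{reduction}, the reduction of $Z_H(V)$ is $(\cO(\GG^g)\otimes V)^\GG$, in degree zero. So $Z_H(V)$ is a flat $\Lambda$-module in degree zero, and $Z_H$ is a functor on $\SkCat(\Sigma)$.

\begin{lemma}\label{handle}
If $c$ bounds a disk in $H$, then $\cupp_V^c\cdot1=\cupp_V\cdot1$ in $Z_H(V\otimes V^\vee)$.
\end{lemma}
\begin{proof}
Let $D$ be a neighborhood of the disk. It is a cobordism from an annulus around $c$ to the empty surface. By naturality it suffices to prove the identity in $Z_D$.

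Since $\Loc_\GG(D)=\sB\GG$, the reduction of $Z_D(V)$ is $V^\GG$. So for $V$ placed in a small disk of the annulus, the map $\cC(\one,V)\to Z_D(V)$, $s\mapsto s\cdot1$, is an isomorphism. Hence there is a unique endomorphism $\theta_V$ of $V$ with
\[
\cupp^c_V\cdot1=(\theta_V\otimes1)\,\cupp_V\cdot1~.
\]
It is natural in $V$, because coupons slide along the arcs. It is the identity modulo $\hbar$, because the holonomy along $c$ is trivial on $\Loc_\GG(D)$.

The morphism $\cupp^c_{V\otimes V'}$ consists of two nested long arcs, with the $V'$-arc nearer to the handle. Apply the displayed relation to that arc. It becomes short and carries $\theta_{V'}$. It now lies beside the long $V$-arc, so we may isotope the $V$-arc to be the nearer one and apply the relation again. This gives $\theta_{V\otimes V'}=\theta_V\otimes\theta_{V'}$. So $\theta$ is a monoidal automorphism of the identity functor, trivial modulo $\hbar$. It is trivial by the proof of Lemma~\ref{drinfeld}.
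\end{proof}

\begin{prop}\label{handlebody}
The map $s\mapsto s\cdot1$ induces an isomorphism $\Sk(H;-)\cong Z_H$.
\end{prop}
\begin{proof}
The map is defined by Lemma~\ref{handle}. Modulo $\hbar$, Proposition~\ref{surfaces} identifies $\SkCat(\Sigma)(\emptyset,V)$ with the equivariant $V$-valued functions on the scheme of homomorphisms $\rho\colon\pi_1\Sigma\to\GG$. The relations $\cupp^{c_i}-\cupp$ become the matrix coefficients of $\rho(c_i)-1$. These generate the ideal of the subscheme $\GG^g$. As $\GG$ is reductive, the map is an isomorphism modulo $\hbar$. Its target is flat and $\hbar$ is nilpotent, so it is an isomorphism.
\end{proof}

The same argument, with arrows reversed, applies to a handlebody $H'$ viewed as a cobordism from the empty surface.

\subsection{Closed $3$-Manifolds}
Let $M$ be closed, connected, and framed. An oriented surface $F\subset M$ inherits a framing of $F\times\RR$. By Proposition~\ref{surfaces}, it defines a map
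\[
w_F\colon\SkAlg(F)\cong H^0Z_\lambda(F\times\RR)\longrightarrow H^0Z_\lambda(M)~.
\]

\begin{definition}
Let $L\subset M$ be a framed oriented link labelled by representations, and let $F$ be the union of annuli defining its framing. The {\em Wilson observable} $W_L$ is the image under $w_F$ of the labelled core of $F$.
\end{definition}

Modulo $\hbar$, the observable $W_L$ is the product of the traces of the holonomies along the components of $L$.

Choose a Heegaard splitting $M=H\cup_\Sigma H'$. Write $S=\SkAlg(\Sigma)$. Let $I$ and $I'$ be the kernels of the maps from $S$ to the skein modules of $H$ and $H'$. They are a left ideal and a right ideal.

\begin{theorem}\label{skein}
The map $w_\Sigma$ induces an isomorphism
\[
\Sk(M)=S/(I+I')\xrightarrow{\ \cong\ }H^0Z_\lambda(M)~.
\]
It is independent of the Heegaard splitting, and it sends $L$ to $W_L$.
\end{theorem}
\begin{proof}
By Theorem~\ref{gluing}, $Z_\lambda(M)$ is the derived tensor product of $Z_{H'}$ and $Z_H$ over $\cS(\Sigma)$. All three are connective. By Propositions~\ref{surfaces} and~\ref{handlebody},
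\[
H^0Z_\lambda(M)\cong\Sk(H';-)\otimes_{\SkCat(\Sigma)}\Sk(H;-)~.
\]
The right side is $\Sk(M)$, by Walker's gluing formula \cite[\S2]{GJS}. Both factors are quotients of the functors represented by $\emptyset$, so it is also $S/(I+I')$. The isomorphism sends the class of $s\in S$ to $w_\Sigma(s)$.

Isotopic splittings give the same map, by functoriality. If $\Sigma'$ is a stabilization of $\Sigma$, both contain the complement $\Sigma^*$ of a disk in $\Sigma$. The map $\SkAlg(\Sigma^*)\to\Sk(M)$ is surjective, and its composite with either isomorphism is $w_{\Sigma^*}$. So the two agree, and independence follows from the Reidemeister--Singer theorem. Finally, the annuli around any link lie on some Heegaard surface. To see this, thicken them to solid tori and add $1$-handles away from the annuli until both sides are handlebodies.
\end{proof}

This proves Theorem~\ref{main.qg}(3).

\subsection{Restriction to Open Sets}
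For $U\subset\Ch(M)$ open, let $Z_\lambda(M;U)$ be the complex of sections of $|\cP_M|$ over the de Rham stack of the preimage of $U$ in $\Loc_\GG(M)$. The character variety $\Ch(M)$ is closed in $\Ch(\Sigma)$.

Let $f\in\cO(\Ch(\Sigma))=S/\hbar$, and lift it to $S$. As $S/\hbar$ is commutative, the operator $[f,-]$ is nilpotent. So the powers of $f$ form an Ore set, and the localization $S_f$ is flat over $S$ on both sides.

\begin{prop}\label{localized}
The isomorphism of Theorem~\ref{skein} extends to an isomorphism
\[
S_f/(S_fI+I'S_f)\cong H^0Z_\lambda(M;\{f\neq0\})~.
\]
\end{prop}
\begin{proof}
Let $C$ be $Z_\lambda(\Sigma\times\RR)$ or $Z_H(\emptyset)$, and let $C_f$ be the corresponding complex of sections over $\{f\neq0\}$. The element $f$ acts invertibly on the cohomology of $C_f/\hbar^j$, since it does so for $j=1$. We obtain maps
\[
S_f\otimes_SH^*(C/\hbar^j)\longrightarrow H^*(C_f/\hbar^j)~,\qquad1\leq j\leq m~.
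\]
They are isomorphisms for $j=1$. By flatness and the five lemma, they are isomorphisms for all $j$.

So over $\{f\neq0\}$, the endomorphisms of $\emptyset$ have $H^0=S_f$, and the value of $Z_H$ on $\emptyset$ is $S_f/S_fI$. Likewise the value of $Z_{H'}$ is $S_f/I'S_f$. The objects of $\cS(\Sigma)$ still generate and have connective mapping complexes. The two modules are still generated by $1$. Both facts can be checked modulo $\hbar$, where they follow from reductivity. Now repeat the first paragraph of the proof of Theorem~\ref{skein}, using Remark~\ref{opens}.
\end{proof}

\subsection{Expectation Values}\label{sub.expect}
We return to coefficients in $\CC\hb$.

\begin{lemma}\label{nondeg}
Let $\rho$ be a nondegenerate local system on $M$. Then $\rho$ is an isolated reduced point of $\Ch(M)$, and $H^0Z_\lambda(M;\{\rho\})$ is the free $\CC\hb$-module generated by the unit.
\end{lemma}
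\begin{proof}
Write $\Loc_\GG(M)=\Spec(R)/\GG$, where $\Spec(R)$ is the derived scheme of representations. The orbit of $\rho$ is closed, since $\rho$ is semisimple. It is an open subscheme of $\Spec(H^0R)$, since $H^1(M;\ad\rho)=0$. This proves the first claim.

By Poincar\'e duality, $H^2(M;\ad\rho)=0$. So along the orbit, the fibers of the cotangent complex of $R$ have no cohomology in degree $-1$. As the orbit is smooth, this forces $H^{-1}R=0$ there. Hence the reduction of the complete complex $C=Z_\lambda(M;\{\rho\})$ is connective, with $H^0=\CC\cdot1$ and $H^{-1}=0$. The long exact sequence shows that $H^0C$ has no $\hbar$-torsion and that $H^0C/\hbar=\CC\cdot1$. By completeness it is free on $1$.
\end{proof}

\begin{definition}
The {\em perturbative expectation value} $\langle L\rangle_\rho\in\CC\hb$ is defined by the equation $W_L=\langle L\rangle_\rho\cdot1$ in $H^0Z_\lambda(M;\{\rho\})$.
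\end{definition}

\begin{remark}
If $\ad\rho$ is acyclic, the fiber $|\cP_M(\rho)|$ is also freely generated by the unit. Then $\langle L\rangle_\rho$ can be computed in that fiber, which is perturbation theory about the single connection $\rho$. For reducible $\rho$, it is important to take sections over the whole component, which imposes invariance under the stabilizer.
\eop\end{remark}

\section{Chern--Simons Theory at Large Level}\label{sec.wrt}

In this section we prove Theorem~\ref{main.wrt} and Corollaries~\ref{main.cor} and~\ref{main.int}. Let $\GG={\sf SL}_2$, let $\lambda$ be dual to the trace form, and write $t=u\lambda$ and $A=-e^{u/4}$. By Proposition~\ref{firstorder},
\[
\CC\hb=\CC[\![u]\!]=\CC[\![A+1]\!]~.
\]
Label every component of a link by the standard representation, and include a factor $-1$ for each component. This identifies the skein modules above with the Kauffman bracket skein modules at $A$ \cite{Sik,Bar}. The latter are defined over $\ZZ[A^{\pm1}]$. At $A=-1$, a knot in the homotopy class $\gamma$ becomes the function $-{\sf tr}\,\rho(\gamma)$.

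A series $g\in\CC[\![u]\!]$ defines an element of $\OO$ as follows. Choose a smooth function of $s\in\RR$ whose Taylor series is $g(2\pi is)$, and evaluate it at $s=1/r$. This ring homomorphism sends $A$ to $(A_r)_r$.

\subsection{Curve Operators}
We use the following properties of the Witten--Reshetikhin--Turaev theory at $A_r$, from~\cite{BHMV}.
\begin{itemize}
\item A closed surface, possibly with marked points labelled by the standard representation, has a finite-dimensional state space with a definite Hermitian form. Reflected cobordisms give adjoint operators.
\item Links in $\Sigma\times[0,1]$ act on the state space of $\Sigma$. This defines a representation $T_r$ of the skein algebra at $A=A_r$. Multicurves, which span the skein algebra, act by self-adjoint operators.
\item For a Heegaard splitting of genus $g$ there are vectors $v_r$ and $v'_r$, given by the two handlebodies, with $Z_r(M,L)=\langle v'_r,T_r(L)v_r\rangle$. If $s$ vanishes in the skein module of $H$, then $T_r(s)v_r=0$. If it vanishes in that of $H'$, then $\langle v'_r,T_r(s)\,\cdot\,\rangle=0$.
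\item One has $\|v_r\|^2=\|v'_r\|^2=\bigl(\sqrt{2/r}\,\sin(\pi/r)\bigr)^{1-g}$. This is $O(r^\nu)$, with $\nu=3(g-1)/2$.
\end{itemize}
The framing of $M$ changes $Z_r$ only by a phase, which we absorb into $v'_r$.

\begin{lemma}\label{norm}
Each $\gamma\in\pi_1\Sigma$ is represented by a knot $K_\gamma$ with $\|T_r(K_\gamma)\|\leq2$ for all $r$. For each element $s$ of the skein algebra over $\CC[A^{\pm1}]$, the sequence $\|T_r(s)\|$ is bounded.
\end{lemma}
\begin{proof}
Form $K_\gamma$ by creating two marked points with a small cup, moving one of them along $\gamma$, and closing with a small cap. The cup and the cap each have norm $|A_r^2+A_r^{-2}|^{1/2}\leq\sqrt2$. The motion is an isometry, since its reflection is its inverse. This proves the first claim. If $\gamma$ is simple, then $K_\gamma$ is isotopic to $\gamma$ up to framing, and a change of framing multiplies $T_r$ by a phase. Simple closed curves generate the skein algebra, and the second claim follows.
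\end{proof}

Let $\BB$ be the ${\sf C}^*$-algebra of bounded sequences of operators on the state spaces of $\Sigma$. By Lemma~\ref{norm}, the $T_r$ define a homomorphism $T$ from the skein algebra to $\BB$.

\begin{lemma}\label{elliptic}
Let $f$ be an element of the skein algebra whose value at $A=-1$ vanishes at no ${\sf SU}(2)$-character of $\Sigma$. Then $T_r(f)$ is invertible for large $r$, with uniformly bounded inverse.
\end{lemma}
\begin{proof}
Let $\BB_0\subset\BB$ be the ideal of sequences tending to zero. As $A_r\to-1$, the map $T$ induces a homomorphism $\cO(\Ch(\Sigma))\to\BB/\BB_0$. Its image is commutative and is spanned by self-adjoint elements. So the closure of the image is the algebra of continuous functions on a compact space.

A point of this space gives a point of $\Ch(\Sigma)$, represented by a semisimple $\rho\colon\pi_1\Sigma\to{\sf SL}_2(\CC)$. By Lemma~\ref{norm}, $|{\sf tr}\,\rho(\gamma)|\leq2$ for every $\gamma$. Then $\rho$ has bounded image. This is clear if $\rho$ is diagonal. If $\rho$ is irreducible, its image spans the matrix algebra, and each element is determined by its traces against a fixed basis taken from the image. Hence $\rho$ is conjugate into ${\sf SU}(2)$.

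Therefore $T(f)$ vanishes at no point of the compact space, and it is invertible in $\BB/\BB_0$. This is the claim.
\end{proof}

\subsection{The State}

\begin{proof}[Proof of Theorem~\ref{main.wrt}]
The set $C=\Ch(M)\smallsetminus U$ is closed in $\Ch(\Sigma)$. It contains no ${\sf SU}(2)$-character of $\Sigma$, because $\pi_1\Sigma\to\pi_1M$ is surjective. Let $f_1,\dots,f_k$ generate its ideal, and set $f=\sum_if_i\bar f_i$. Here the bar is the antilinear involution fixing the trace functions. Then $f$ vanishes on $C$ and is positive on the ${\sf SU}(2)$-characters of $\Sigma$. By restricting sections, we may assume that $U=\Ch(M)\cap\{f\neq0\}$. Lift $f$ to the skein algebra.

Fix $m$, and let $S$ be the skein algebra over $\Lambda=\CC[A^{\pm1}]/(A+1)^m$. Since $A_r+1=O(1/r)$, the map $T$ induces a homomorphism $S\to\BB/r^{-m}\BB$. By Lemma~\ref{elliptic} it sends $f$ to a unit, so it extends to $S_f$. Let $\ell^\infty$ denote the bounded sequences of numbers. Composing with $b\mapsto(\langle v'_r,b_rv_r\rangle)_r$ gives a $\Lambda$-linear map
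\[
\mathsf Z_m\colon S_f\longrightarrow r^\nu\ell^\infty/r^{\nu-m}\ell^\infty~.
\]
The ideals $I$ and $I'$ are spanned by reductions of skeins over $\CC[A^{\pm1}]$ that vanish in $H$ and in $H'$. So $\mathsf Z_m$ kills $S_fI$ and $I'S_f$. By Proposition~\ref{localized}, it is a functional on $H^0Z_\lambda(M;U)/\hbar^m$. By Theorem~\ref{skein}, it sends $W_L$ to $(Z_r(M,L))_r$.

These functionals are compatible as $m$ varies. The inverse limit of their targets is $r^\nu\ell^\infty$ modulo the sequences that are $O(r^{-\infty})$. Indeed, a compatible family $a^{(m)}$ is represented by the sequence $a^{(m(r))}_r$, where $m(r)$ tends to infinity slowly enough. The limit of the $\mathsf Z_m$ is the required functional.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main.cor}]
By Lemma~\ref{nondeg}, each ${\sf SU}(2)$-character is an isolated point of $\Ch(M)$. By compactness there are finitely many, and they form an open set $U$. By the same lemma, $H^0Z_\lambda(M;U)$ is free on the units $1_\rho$ of its components, and
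\[
W_L=\sum_\rho\langle L\rangle_\rho\,1_\rho~.
\]
Apply $\mathsf Z$, and set $z_\rho=\mathsf Z(1_\rho)$.
\end{proof}

\begin{remark}
The proof shows that $z_\rho(r)=O(r^\nu)$. Truncating each series $\langle L\rangle_\rho$ modulo $u^m$ therefore computes $Z_r(M,L)$ with an error that is $O(r^{\nu-m})$.
\eop\end{remark}

\subsection{Integrality}
The algebraic side of Proposition~\ref{localized} makes sense over any coefficient ring, and this gives the last result.

\begin{proof}[Proof of Corollary~\ref{main.int}]
Let $I$ and $I'$ now be the handlebody ideals in the skein algebra over $\ZZ[A^{\pm1}]$. Let $O$ be the quotient of the skein algebra by $A+1$, $I$, and $I'$. It is a commutative ring, and it is finitely generated by~\cite{Bul}. Its complexification is $\cO(\Ch(M))$.

By Lemma~\ref{nondeg}, $\rho$ is an isolated reduced point of this complexification, so $K$ is a number field. Spreading out, we find $R=\cO_K[1/\Delta]$ and $f\in O\otimes R$ such that evaluation at $\rho$ is an isomorphism $(O\otimes R)_f\cong R$. Lift $f$ to the skein algebra $S$ over $R[A^{\pm1}]/(A+1)^m$.

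The module $S_f/(S_fI+I'S_f)$ reduces to $R$ modulo $A+1$. As $A+1$ is nilpotent, the module is generated by the empty link. So every link satisfies $L=c_L\cdot\emptyset$ in it, for some $c_L\in R[A^{\pm1}]/(A+1)^m$. Extend scalars to $\CC$. The set $\{f\neq0\}$ meets $\Ch(M)$ only in $\rho$, so Proposition~\ref{localized} gives $\langle L\rangle_\rho\equiv c_L$ modulo $(A+1)^m$. The ring $R$ depends on neither $m$ nor $L$, which proves the claim.
\end{proof}

\begin{thebibliography}{CPTVV}

\bibitem[AS]{AS} S.~Axelrod and I.~M.~Singer. Chern--Simons perturbation theory II. {\em J. Differential Geom.} 39 (1994).

\bibitem[AF]{AF} D.~Ayala and J.~Francis. Factorization homology of topological manifolds. {\em J. Topol.} 8 (2015).

\bibitem[Bar]{Bar} J.~W.~Barrett. Skein spaces and spin structures. {\em Math. Proc. Cambridge Philos. Soc.} 126 (1999).

\bibitem[BBJ]{BBJ} D.~Ben-Zvi, A.~Brochier, and D.~Jordan. Integrating quantum groups over surfaces. {\em J. Topol.} 11 (2018).

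\bibitem[BZFN]{BZFN} D.~Ben-Zvi, J.~Francis, and D.~Nadler. Integral transforms and Drinfeld centers in derived algebraic geometry. {\em J. Amer. Math. Soc.} 23 (2010).

\bibitem[BHMV]{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum, and P.~Vogel. Topological quantum field theories derived from the Kauffman bracket. {\em Topology} 34 (1995).

\bibitem[Bul]{Bul} D.~Bullock. A finite set of generators for the Kauffman bracket skein algebra. {\em Math. Z.} 231 (1999).

\bibitem[CPTVV]{CPTVV} D.~Calaque, T.~Pantev, B.~To\"en, M.~Vaqui\'e, and G.~Vezzosi. Shifted Poisson structures and deformation quantization. {\em J. Topol.} 10 (2017).

\bibitem[CM]{CM} L.~Charles and J.~March\'e. Knot state asymptotics I, II. {\em Publ. Math. Inst. Hautes \'Etudes Sci.} 121 (2015).

\bibitem[Coo]{Coo} J.~Cooke. Excision of skein categories and factorisation homology. {\em Adv. Math.} 414 (2023).

\bibitem[CFG]{CFG} K.~Costello, J.~Francis, and O.~Gwilliam. Chern--Simons factorization algebras and knot polynomials. arXiv:2602.12412.

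\bibitem[DGLZ]{DGLZ} T.~Dimofte, S.~Gukov, J.~Lenells, and D.~Zagier. Exact results for perturbative Chern--Simons theory with complex gauge group. {\em Commun. Number Theory Phys.} 3 (2009).

\bibitem[Dr]{Dr} V.~G.~Drinfeld. Quasi-Hopf algebras. {\em Leningrad Math. J.} 1 (1990).

\bibitem[FGK]{FGK} J.~Francis, O.~Gwilliam, and R.~Kaipa. Quantization of Betti mapping stacks. arXiv:2611.16137.

\bibitem[GJS]{GJS} S.~Gunningham, D.~Jordan, and P.~Safronov. The finiteness conjecture for skein modules. {\em Invent. Math.} 232 (2023).

\bibitem[GS]{GS} S.~Gunningham and P.~Safronov. Deformation quantization and perverse sheaves. arXiv:2312.07595.

\bibitem[KKMP]{KKMP} E.~Karlsson, C.~Keller, L.~M\"uller, and J.~Pulmann. Deformation quantization via categorical factorization homology. Preprint, 2024.

\bibitem[LVdB]{LVdB} W.~Lowen and M.~Van den Bergh. On compact generation of deformed schemes. {\em Adv. Math.} 244 (2013).

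\bibitem[HA]{HA} J.~Lurie. {\em Higher Algebra}. 2017.

\bibitem[MN]{MN} J.~March\'e and M.~Narimannejad. Some asymptotics of topological quantum field theory via skein theory. {\em Duke Math. J.} 141 (2008).

\bibitem[Oht]{Oht} T.~Ohtsuki. A polynomial invariant of rational homology $3$-spheres. {\em Invent. Math.} 123 (1996).

\bibitem[Sik]{Sik} A.~S.~Sikora. Skein theory for $SU(n)$-quantum invariants. {\em Algebr. Geom. Topol.} 5 (2005).

\bibitem[Tom]{Tom} N.~Tomi\'c. AKSZ construction for shifted Poisson structures. arXiv:2601.04064.

\bibitem[Wit]{Wit} E.~Witten. Quantum field theory and the Jones polynomial. {\em Comm. Math. Phys.} 121 (1989).

\end{thebibliography}

\end{document}
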